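\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\bu{\mathbf{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Real}{Re}
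\DeclareMathOperator*{\Res}{Res}
\newcommand{\bs}{\backslash}

\begin{document}

\title[The constant of the cubic theta function]{Galois Periods and Metaplectic Theta Functions: the constant of the cubic theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier coefficients of the cubic theta function of a number field $E$ are known to be Gauss sums, up to a common factor. This factor, the residue of Kubota's Dirichlet series at $s=5/6$, was computed by Patterson for $E=\Q(\omega)$. We compute it, including its argument and its dependence on the places above $3$, for every field $E=F(\omega)$ with $\omega\notin F$. This covers all CM fields and all Galois number fields that contain $\omega$. The answer is a finite sum of products of local Airy integrals. The proof evaluates the period of the theta function over $\SL_2(F)\bs\SL_2(\A_F)$ in two ways, and both evaluations hold for coverings of any odd degree.
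\end{abstract}

\maketitle

\section*{Introduction}
Kummer noticed in 1846 that cubic Gauss sums seem to favor the right half-plane. The explanation came much later, from automorphic forms. Kubota \cite{Ku1,Ku2} constructed the $n$-fold covering of $\SL_2$ over a number field containing the $n$-th roots of unity, and found that the Fourier coefficients of its Eisenstein series are Dirichlet series of $n$-th order Gauss sums. The Eisenstein series has a pole whose residue is called the $n$-th order theta function, and the Fourier coefficients of this function measure the bias of the Gauss sums.

Let $\omega$ be a primitive cube root of unity. For $n=3$ and the field $\Q(\omega)$, Patterson \cite{P77} computed all of these coefficients (see also \cite{P82}). His formula is the starting point of the study of cubic Gauss sums at primes \cite{P78,HBP,DR}. Deligne \cite{Del} traced the appearance of Gauss sums in the formula to the uniqueness of local Whittaker models, and Kazhdan and Patterson \cite{KP} developed the theory for $\GL_r$ over an arbitrary global field.

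Uniqueness determines a functional only up to a scalar. Over a general field the cubic theta function has therefore been known only ``up to the ambiguity of a constant'', as Patterson put it in \cite{P14}. The theta function is normalized by its constant term, so this ambiguity is not a matter of convention: the missing number is the coefficient of the main term in the asymptotics of sums of cubic Gauss sums. The Rankin--Selberg method pairs the theta function with its complex conjugate, and can only detect the absolute value of this number. As far as we know, $\Q(\omega)$ is the only number field for which the number itself has been found.

Here we determine the constant for every number field with an automorphism of order $2$ that inverts $\omega$. Such an automorphism provides a period which is linear in the theta function. We recall Patterson's value in \S~\ref{intro old} and state the general formula in \S~\ref{intro new}.

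\subsection{The field $\Q(\omega)$}\label{intro old}
For a squarefree $c\equiv1\,(3)$ in $\Z[\omega]$, let $g(c)$ be the cubic Gauss sum modulo $c$, normalized to have absolute value $1$, and let $\cN c$ be the norm of $c$. Patterson's result can be written in the form
\begin{align}\label{eq:Patterson}
\Res_{s=5/6}\sum_{c}\frac{g(c)}{\cN c^{s}}=\frac{\pi}{4\sqrt3\,\zeta_{\Q(\omega)}(2)}\cdot\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.
\end{align}
The first factor is the density of the squarefree ideals prime to $3$. The second equals the Airy integral $\int_{\R}e^{2\pi i a^3}da$. In general there will be one such integral for each place in a finite set.

\subsection{Fields with an involution}\label{intro new}
Let $F$ be any number field with $\omega\notin F$, let $E=F(\omega)$, and denote the nontrivial automorphism of $E/F$ by $x\mapsto\bar x$. Every CM field containing $\omega$ arises in this way. So does every Galois number field containing $\omega$: take for $F$ the fixed field of a complex conjugation.

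Let $\A$ be the ring of adeles of $F$ and $\psi$ be a nontrivial character of $F\bs\A$. Let $S$ be a finite set of places of $F$ containing the archimedean places, the places above $3$ and those where $\psi$ is ramified, and let $S_E$ be the set of places of $E$ above $S$. Write $(\cdot,\cdot)_w$ for the cubic Hilbert symbol at a place $w$ of $E$, and $(\cdot,\cdot)_S$ for the product over $w\in S_E$.

Let $C_S$ be the set of $c\in E^*/E^{*3}$ such that $\val_w(c)\equiv0$ or $1$ modulo $3$ for every $w\notin S_E$. For $c\in C_S$, let $\mathfrak c$ be the product of the primes $w\notin S_E$ with $\val_w(c)\equiv1$. The normalized Gauss sum is
\begin{align*}
g(c)=\prod_{w|\mathfrak c}q_w^{-1/2}\int\limits_{|x|_w=q_w}(x,c)_w\,\psi(\Tr_{E/F}x)\,dx,
\end{align*}
where $q_w$ is the order of the residue field and $\cO_w$ has volume $1$. For a function $\Phi$ on the finite group $E_S^*/E_S^{*3}$, Kubota's series is
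\begin{align}\label{eq:Kubota intro}
D(s,\Phi)=\sum_{c\in C_S}g(c)\Phi(c)\,\cN\mathfrak c^{-s}.
\end{align}

For $v\in S$ and $y\in F_v^*$, let $A_v(y)$ be the regularized value of $|y|_v^{1/3}\int_{F_v}\psi_v(ya^3)\,da$. It is a finite sum of Tate gamma factors, see \eqref{eq:Airy}. Let $\cK_S$ be the finite group of $k\in F^*/F^{*3}$ whose valuations outside $S$ are divisible by $3$. Our main result is the following.
\begin{theorem*}[Theorem~\ref{theorem:main}]
For every $\Phi$,
\begin{align*}
\Res_{s=5/6}D(s,\Phi)=\frac{\Res_{s=1}\zeta_E^S(s)}{3^{|S_E|}\,\zeta_E^S(2)}
\sum_{c\in E_S^*/E_S^{*3}}\Phi(c)\sum_{k\in\cK_S}(c,k\bar c)_S\prod_{v\in S}A_v\Big(\frac{k}{c\bar c}\Big).
\end{align*}
\end{theorem*}
Nothing is assumed about class numbers, units or the decomposition of $3$. Theorem~\ref{theorem:main} also gives all the other Fourier coefficients, for every vector in the theta representation. As a consequence, the Gauss sums $(\bar c,c)_S\,g(c)$ are biased in the direction of the positive real axis over each of these fields (Corollary~\ref{corollary:positive}).

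The proof works with a covering of any odd degree $n$, over a quadratic extension $E/F$ whose involution inverts the $n$-th roots of unity. The covering of $\SL_2(\A_E)$ is then split over $\SL_2(\A)$, and for a theta function $\theta$ we can consider
\begin{align*}
\cP(\theta)=\int\limits_{\SL_2(F)\bs\SL_2(\A)}\theta(h)\,dh.
\end{align*}
The first evaluation of this integral unfolds the Eisenstein series and makes no use of Whittaker models.
\begin{theorem*}[Theorem~\ref{theorem:period}]
The period $\cP(\theta)$ is given by the explicit formula \eqref{eq:period}, which involves the inducing data only at the places of $S$.
\end{theorem*}
The second evaluation uses the equidistribution of long closed horocycles.
\begin{theorem*}[Theorem~\ref{theorem:horocycle}]
The period $\cP(\theta)$ is the limit \eqref{eq:horocycle} of sums of the Fourier coefficients of $\theta$ whose index belongs to $F$.
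\end{theorem*}
When $n=3$, the coefficients with index in $F$ are the unknown constant multiplied by Gauss sums to moduli in $F$. These Gauss sums are positive, so the limit can be computed and we can solve for the constant.

\subsection{Related work and the range of the method}
The restriction of an automorphic form over $E$ to the group over $F$, and the resulting series of coefficients with index in $F$, go back to Asai \cite{Asai}; see also \cite{HLR,Fl}. Our treatment of the truncated Eisenstein series follows Jacquet and Lai \cite{JL}, and Jacquet, Lapid and Rogawski \cite{JLR}. The triviality of Kubota's character on $\SL_2(\Z)$ is already used in Patterson's work on $\Q(\omega)$ \cite{P77,P82}. The triviality of cubic Gauss sums to rational moduli is classical, and is familiar from the study of cubic Dirichlet characters \cite{BY}. The Hecke relations of \S~\ref{Hecke} are known \cite{P77,KP}; we include a short proof because the normalization matters.

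Recently Mao \cite{Mao} computed the first moment of the exponential sums with phase $x^3-3x$ over any number field. He also uses the equidistribution of horocycles, applied to a theta function on the linear group $\SL_2$. That work involves no forms on the cubic covering, and its constant is a different one.

Our method needs the involution. It does not determine the constant for a field such as $\Q(\omega,\sqrt{1+3\omega})$, where no automorphism inverts $\omega$, and this case remains open. For odd $n\geq5$ the individual coefficients are not determined by the Hecke relations, and Theorems~\ref{theorem:period} and \ref{theorem:horocycle} evaluate only their average over $F$.

\subsection{Contents of the sections}
Section~\ref{Preliminaries} sets up the covering, the Eisenstein series and Kubota's series. Its main point is Lemma~\ref{lemma:nu}, which trivializes the cocycle on the open orbit of $\SL_2(F_v)$. The two evaluations of the period are given in \S~\ref{global}. The computations at the unramified places are collected in \S~\ref{unramified}. In \S~\ref{conclusion} we prove the main theorem and recover \eqref{eq:Patterson} from it.

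\section{Preliminaries}\label{Preliminaries}
\subsection{The fields}\label{fields}
Let $n\geq3$ be odd. Let $E/F$ be a quadratic extension of number fields, with involution $x\mapsto\bar x$ and quadratic Hecke character $\eta$. Assume that $E$ contains the group $\mu_n$ of all $n$-th roots of unity, and that $\bar\zeta=\zeta^{-1}$ for $\zeta\in\mu_n$. Then $\mu_n\cap F=\{1\}$. Fix an embedding $\mu_n\subset\C^*$ and a generator $\zeta$, and put
\begin{align*}
\iota=(\zeta-\zeta^{-1})^n,\qquad \ell(x)=(x-\bar x)/\iota=\Tr_{E/F}(x/\iota).
\end{align*}
At the finite places not dividing $n$, the extension $E=F(\zeta)$ is unramified and $\iota$ is a unit.

Places of $F$ are denoted $v$, places of $E$ are denoted $w$, and $E_v=\prod_{w|v}E_w$. Absolute values are normalized. For an element of $E_v$, of a product of such algebras, or of $\A_E$, we write $|x|_E=|x\bar x|$. Fix a nontrivial character $\psi$ of $F\bs\A$ and put $\psi_E=\psi\circ\ell$. Let $S$ be a finite set of places of $F$ containing the archimedean places, the places dividing $n$ and those where $\psi$ is ramified. Then $\psi_E$ is unramified outside $S_E$. A subscript $S$ denotes the product over the places in or above $S$.

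Additive measures are self-dual with respect to $\psi$ and $\psi_E$. If $x=a+\iota y/2$ with $a,y\in F_v$, then $\ell(x)=y$ and $dx=da\,dy$. Multiplicative measures are $dx/|x|$ at the places in or above $S$, and give the units volume $1$ elsewhere. By \cite{Tate}, the groups of idele classes of absolute value $1$ of $F$ and of $E$ then have volumes
\begin{align*}
r_F=\Res_{s=1}\zeta_F^S(s),\qquad r_E=\Res_{s=1}\zeta_E^S(s).
\end{align*}

Let $(\cdot,\cdot)_w$ be the $n$-th order Hilbert symbol, and $(\cdot,\cdot)_v=\prod_{w|v}(\cdot,\cdot)_w$. Since $n$ is odd, $(x,-1)_w=(x,x)_w=1$. The symbol is Galois equivariant, so $(\bar x,\bar y)_v=(x,y)_v^{-1}$. It follows that for $x,y\in E_v^*$ and $a,b\in F_v^*$,
\begin{align}\label{eq:symbols}
(a,b)_v=1,\qquad(\bar x,a)_v=(x,a)_v^{-1},\qquad(x,\bar y)_v=(y,\bar x)_v.
\end{align}

\subsection{The covering group}\label{covering}
Let $G=\SL_2$ over $E$, let $B$ be the upper triangular subgroup, and put $\bu(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$. For $g\in G(E_w)$ with bottom row $(c,d)$, put $\mathrm{x}(g)=c$ if $c\ne0$, and $\mathrm{x}(g)=d$ otherwise. The covering $\widetilde G(E_w)=G(E_w)\times\mu_n$ is defined by Kubota's cocycle \cite{Ku1}
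\begin{align*}
\beta_w(g,g')=\Big(\frac{\mathrm{x}(gg')}{\mathrm{x}(g)},\frac{\mathrm{x}(gg')}{\mathrm{x}(g')}\Big)_w.
\end{align*}
For $w\notin S_E$ it is split over $G(\cO_w)$ by $g\mapsto\langle g,\varsigma_w(g)\rangle$, where $\varsigma_w(g)=(c,d)_w$ if $0<|c|_w<1$ and $\varsigma_w(g)=1$ otherwise \cite{Ku2}. The group $\widetilde G(\A_E)$ is the restricted product of the local coverings, modulo the elements of $\bigoplus_w\mu_n$ whose product is $1$. Both $G(E)$ and $\bu(\A_E)$ are embedded in it by $g\mapsto\prod_w\langle g,1\rangle$.

A genuine function on $\widetilde G(E_w)$ which is left invariant under $\bu(E_w)$ is determined by its values on the elements $\langle g,1\rangle$, and these depend only on the bottom row $x$ of $g$. We regard it as a function $f(x)$ on $E_w^2-\{0\}$. The cocycle $\beta_w(g,g')$ also depends on $g$ only through $x$, and right translation by $\langle g',1\rangle$ is given by
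\begin{align*}
(g'\cdot f)(x)=\beta_w(x,g')f(xg').
\end{align*}

\subsection{Local sections}\label{sections}
Put $\|(c,d)\|_w=\max(|c|_w,|d|_w)$ at a finite place, and $\|(c,d)\|_w=|c|_w+|d|_w$ at an archimedean place (these are all complex). For $z\in\C$, let $V_w(z)$ be the space of smooth genuine functions as above, $\mathrm{SU}(2)$-finite when $w$ is archimedean, such that
\begin{align*}
f(u^nx)=|u|_w^{-n(1+z)}f(x),\qquad u\in E_w^*.
\end{align*}
A family $f\in V_w(z)$ is standard if $\|x\|_w^{1+z}f(x)$ does not depend on $z$. Every element of $V_w(z_0)$ lies in a unique standard family. For $\Real(z)>0$, $c\in E_w^*$ and $m\in E_w$, define
\begin{align}\label{eq:f hat}
\widehat f(c,m)=|c|_w^{1+z}\int\limits_{E_w}f(c,cx)\psi_E(-mx)\,dx.
\end{align}
The integral converges absolutely, and depends only on the class of $c$ modulo $E_w^{*n}$.

Let $w\notin S_E$ and $q=q_w$. Let $f_w^0\in V_w(z)$ be the $G(\cO_w)$-fixed function which is supported on $\{x:\|x\|_w\in q^{n\Z}\}$ and satisfies $f_w^0(0,1)=1$. On a primitive vector $(c,d)$ it equals $(d,c)_w$ if $0<|c|_w<1$, and $1$ otherwise. Let $e_0$ be the characteristic function of $\cO_w^*E_w^{*n}$. Then $\widehat f^0_w(c,m)=0$ for $m\notin\cO_w$, and for $m\in\cO_w$,
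\begin{align}\label{eq:f0 hat}
\widehat f_w^0(c,m)=e_0(c)+\sum_{\substack{l\geq1\\ l\equiv\val_w(c)\,(n)}}q^{-l(1+z)}\int\limits_{|x|_w=q^l}(x,c)_w\,\psi_E(-mx)\,dx.
\end{align}
The first term is the contribution of $x\in\cO_w$. If $n\nmid\val_w(c)$, then $(\cdot,c)_w$ is tamely ramified, and only $l=\val_w(m)+1$ can contribute to the sum. For $\val_w(c)\equiv1\,(n)$ put
\begin{align*}
g_w(c)=\int\limits_{|x|_w=q}(x,c)_w\,\psi_E(x)\,dx,
\end{align*}
and let $e_1(c)=g_w(c)$ for such $c$, and $e_1(c)=0$ otherwise. Then \eqref{eq:f0 hat} gives
\begin{align}\label{eq:f0 special}
\widehat f_w^0(c,0)=\frac{1-q^{-1-nz}}{1-q^{-nz}}\,e_0(c),\qquad
\widehat f_w^0(c,m)=e_0(c)+q^{-1-z}(c,m)_w\,e_1(c)\quad(m\in\cO_w^*).
\end{align}

We will use the following test vectors. Let $\Sigma\supset S_E$ be a finite set of places of $E$, and $\Sigma_0$ be its subset of finite places. Let $\Phi$ be a function on $E_\Sigma^*/E_\Sigma^{*n}=E_{\Sigma_0}^*/E_{\Sigma_0}^{*n}$, and $\phi_0$ be a Schwartz--Bruhat function on $E_{\Sigma_0}$. At $\Sigma_0$ take the function $(c,cx)\mapsto|c|^{-1-z}\Phi(c)\phi_0(x)$, extended by zero to the vectors whose first coordinate is not invertible. At each archimedean place take $\|\cdot\|_w^{-1-z}$. The product $f_\Sigma$ of these functions satisfies
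\begin{align}\label{eq:test}
\widehat f_\Sigma(c,m)=\Phi(c)\widehat\phi_0(m)\phi_\infty(m),
\end{align}
where $\phi_\infty$ is the product of the Fourier transforms of $(1+|x|_w)^{-1-z}$ over the archimedean places. For real $z>0$ the function $\phi_\infty$ is continuous, rapidly decreasing and positive, since $(1+|x|_w)^{-1-z}$ is an average of Gaussians. If $\phi_0$ is the characteristic function of a small neighborhood of $0$, the family $f_\Sigma$ is standard, and $\widehat\phi_0$ is nonzero at any prescribed $m$.

\subsection{The subgroup $H$}\label{H}
Let $H=\SL_2$ over $F$. By \eqref{eq:symbols}, $\beta_v=\prod_{w|v}\beta_w$ is trivial on $H(F_v)$, and for $v\notin S$ the product $\prod_{w|v}\varsigma_w$ is trivial on $H(\cO_v)$. Therefore $h\mapsto\prod_w\langle h,1\rangle$ embeds $H(\A)$ in $\widetilde G(\A_E)$, and on $H(F)$ this agrees with the embedding of $G(E)$.

For $x=(c,d)\in E_v^2$, put $\Delta(x)=\ell(\bar cd)$. Writing $c$ and $d$ as columns, in a basis $(1,\xi)$ of $E_v$ with $\ell(\xi)=1$, identifies $E_v^2$ with the space of $2\times2$ matrices over $F_v$, and $\Delta$ with the determinant. Hence for $y\in F_v^*$, the group $H(F_v)$ acts simply transitively on $X_y=\{x:\Delta(x)=y\}$. The same is true over $F$. Define the measure $d_yx$ on $X_y$ by $dx=d_yx\,dy$. For $y\in F^*$, the product of these measures corresponds to the Tamagawa measure $dh$ of $H(\A)$, for which $[H]=H(F)\bs H(\A)$ has volume $1$. For $t\in E_v^*$,
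\begin{align}\label{eq:scaling}
\int\limits_{X_y}\phi(tx)\,d_yx=|t|_E^{-1}\int\limits_{X_{t\bar ty}}\phi(x)\,d_{t\bar ty}x.
\end{align}

Although the covering is split over $H(F_v)$, the factor $\beta_v(x,h)$ is not trivial. For $x=(c,d)$ with $c\in E_v^*$ and $\Delta(x)\neq0$, put
\begin{align*}
\nu_v(x)=\big(c,\bar c^{\,(n-1)/2}\Delta(x)\big)_v.
\end{align*}
\begin{lemma}\label{lemma:nu}
Let $h\in H(F_v)$ and $\Delta(x)\ne0$. If the first coordinates of $x$ and $xh$ are invertible, then $\nu_v(xh)=\beta_v(x,h)\nu_v(x)$.
\end{lemma}
\begin{proof}
We omit $v$. Let $\left(\begin{smallmatrix}\alpha\\\gamma\end{smallmatrix}\right)$ be the first column of $h$ and put $t=\alpha+\gamma d/c$, so that the first coordinate of $xh$ is $tc$. Since $\Delta(xh)=\Delta(x)$ and $(c,\bar t\,)=(t,\bar c)$,
\begin{align}\label{eq:nu ratio}
\nu(xh)/\nu(x)=(t,\bar t\,)^{(n-1)/2}(t,\bar c)^{n-1}(t,\Delta(x))=(t,\bar t\,)^{(n-1)/2}\,(t,\Delta(x)/\bar c).
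\end{align}
If $\gamma=0$, then $t=\alpha\in F_v^*$, and by \eqref{eq:symbols} this equals $(\alpha,c)=(\alpha,\alpha^2c)=\beta(x,h)$.

Assume $\gamma\ne0$. Then $\ell(t)=\gamma\Delta(x)/(c\bar c)\in F_v^*$. Because $\iota$ is an $n$-th power, the Steinberg relation and \eqref{eq:symbols} give
\begin{align*}
1=(\bar t/t,1-\bar t/t)=(\bar t/t,\ell(t)/t)=(t,\ell(t))^{-2}(t,\bar t\,).
\end{align*}
Thus $(t,\bar t\,)^{(n-1)/2}=(t,\ell(t))^{-1}$, and \eqref{eq:nu ratio} equals $(t,c/\gamma)=(t,tc/\gamma)=\beta(x,h)$.
\end{proof}
Let $f=\otimes_{w|v}f_w$ be a product of functions as in \S~\ref{covering}. By the lemma, the rule
\begin{align*}
f^\flat(xh)=\nu_v(x)\,(h\cdot f)(x),\qquad h\in H(F_v),
\end{align*}
where $x$ has an invertible first coordinate, defines a function $f^\flat$ on $\{\Delta\ne0\}$. It equals $f\nu_v$ wherever $\nu_v$ is defined, and $(h\cdot f)^\flat(x)=f^\flat(xh)$ for all $x$ and $h$.

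\subsection{Airy integrals}\label{Airy}
For a character $\chi$ of $F_v^*/F_v^{*n}$, define $\Gamma_v(\chi)$ by Tate's local functional equation \cite{Tate},
\begin{align}\label{eq:Tate}
\int\limits_{F_v}\phi(y)\chi(y)|y|^{1/n-1}\,dy=\Gamma_v(\chi)\int\limits_{F_v}\widehat\phi(m)\chi^{-1}(m)|m|^{-1/n}\,dm.
\end{align}
Here $\widehat\phi(m)=\int\phi(y)\psi(-my)\,dy$, and the identity holds whenever $\phi$ and $\widehat\phi$ are bounded and integrable. Taking $\phi$ and $\widehat\phi$ nonnegative shows that $\Gamma_v(1)>0$. Put
\begin{align}\label{eq:Airy}
\delta_v(y)=\frac1n\sum_{\chi}\chi(y),\qquad A_v(y)=\frac1n\sum_{\chi}\chi^{-1}(y)\Gamma_v(\chi).
\end{align}
The function $\delta_v$ is supported on $F_v^{*n}$. The index of $F_v^{*n}$ in $F_v^*$ is $n|\mu_n(F_v)|/|n|_v$, so a change of variables gives, for $k\in F_v^*$,
\begin{align}\label{eq:push}
|k|^{1/n}\int\limits_{F_v}\phi(ka^n)\,da=\int\limits_{F_v}\phi(y)\delta_v(y/k)|y|^{1/n-1}\,dy.
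\end{align}
Since $\Gamma_v(\chi)$ is the regularized integral of $\chi(y)|y|^{1/n-1}\psi(y)$, this exhibits $A_v(k)$ as the regularized value of $|k|^{1/n}\int\psi(ka^n)\,da$. Only the definition \eqref{eq:Airy} is used in the proofs.

\subsection{Eisenstein series and theta functions}\label{Eisenstein}
Let $f=\otimes_wf_w$ be a standard family with $f_w=f_w^0$ for almost all $w$. For $x\in E^2-\{0\}$ and $g\in\widetilde G(\A_E)$ we have $(g\cdot f)(x)=f(\gamma g)$, where $\gamma\in G(E)$ has bottom row $x$. Define
\begin{align*}
\cE(g;f,z)=\sum_{x\in(E^2-\{0\})/E^{*n}}(g\cdot f)(x).
\end{align*}
Let $f^B(g)$ be the sum of the terms with $x=(0,t)$. The number of nonzero terms in $f^B(g)$ is bounded, because the valuations of $t$ modulo $n$ are prescribed outside a fixed finite set of places. Thus $\cE(g;f,z)=\sum_{\gamma\in B(E)\bs G(E)}f^B(\gamma g)$ is an ordinary Eisenstein series. It converges absolutely for $\Real(z)>1$, and for $m\in E$,
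\begin{align}\label{eq:Fourier}
\int\limits_{E\bs\A_E}\cE(\bu(x)g;f,z)\psi_E(-mx)\,dx=\mathbf{1}_{m=0}\,f^B(g)+\sum_{c\in E^*/E^{*n}}\prod_w\widehat{g_w\cdot f_w}(c,m).
\end{align}
For $m=0$, denote the last sum by $M(z)f^B(g)$. By \eqref{eq:f0 special}, for a large finite set $\Sigma$ it equals $\zeta_E^\Sigma(nz)/\zeta_E^\Sigma(nz+1)$ multiplied by a finite sum of products $\prod_{w\in\Sigma}\widehat{g_w\cdot f_w}(c,0)$. It therefore has at most a simple pole at $z=1/n$.

Put $\hgt(g)=\prod_w\|(0,1)g\|_w^{-1}$. For an automorphic form $\varphi$ with constant term $\varphi_B$, and a large $T$, the truncation of $\varphi$ is
\begin{align*}
\Lambda^T\varphi(g)=\varphi(g)-\sum_{\gamma\in B(E)\bs G(E),\ \hgt(\gamma g)>T}\varphi_B(\gamma g).
\end{align*}
We use three facts from the general theory, which is developed for covering groups in \cite[\S~I.2, \S~IV.1]{MW}.
\begin{enumerate}
\item[(E1)] The series $\cE(g;f,z)$ admits meromorphic continuation.
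\item[(E2)] The order of a pole of $\cE(\cdot;f,z)$ is the order of the pole of its constant term.
\item[(E3)] The function $\Lambda^T\cE(\cdot;f,z)$ is bounded, locally uniformly in $z$ away from the poles.
\end{enumerate}
The theta function attached to $f$ is
\begin{align*}
\theta_f(g)=\Res_{z=1/n}\cE(g;f,z).
\end{align*}
Its constant term is $O(\hgt(g)^{1-1/n})$, and $\Lambda^T\theta_f$ is bounded by (E3). Its Fourier coefficients are
\begin{align*}
W_m(g,\theta_f)=\int\limits_{E\bs\A_E}\theta_f(\bu(x)g)\psi_E(-mx)\,dx.
\end{align*}

\subsection{Kubota's series}\label{Kubota}
For a finite set $\Sigma\supset S_E$, a function $\Phi$ on $E_\Sigma^*/E_\Sigma^{*n}$ and $m\in E^*$, put
\begin{align*}
D^\Sigma(z,m,\Phi)=\sum_{c\in E^*/E^{*n}}\Phi(c)\prod_{w\notin\Sigma}\widehat f_w^0(c,m).
\end{align*}
By \eqref{eq:Fourier} and \eqref{eq:test}, this series admits meromorphic continuation to $\Real(z)>0$, with at most a simple pole at $z=1/n$. Denote the residue by $R^\Sigma(m,\Phi)$, and write $R^S$ when $\Sigma=S_E$. If $f_w=f_w^0$ outside $\Sigma$ and $g\in\widetilde G(E_\Sigma)$, then
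\begin{align}\label{eq:W and R}
W_m(g,\theta_f)=R^\Sigma\big(m,\widehat{g\cdot f_\Sigma}(\cdot,m)\big).
\end{align}
Here, and whenever we deal with residues, local sections are evaluated at $z=1/n$.

Let $n=3$. Since $\iota$ is a cube and a unit outside $S_E$, the sum $g_w(c)$ does not change when $\psi_E$ is replaced by $\psi\circ\Tr_{E/F}$. Thus by \eqref{eq:f0 special} the series \eqref{eq:Kubota intro} is $D^{S_E}(s-1/2,1,\Phi)$, and its residue at $s=5/6$ is $R^S(1,\Phi)$.

\section{The global period}\label{global}
\subsection{Reduction to the open orbit}
Let $f$ be as in \S~\ref{Eisenstein}. Define
\begin{align*}
\cP(\theta_f)=\int\limits_{[H]}\theta_f(h)\,dh,\qquad
J(f,z)=\int\limits_{[H]}\ \sum_{x\in E^2/E^{*n},\ \Delta(x)\ne0}(h\cdot f)(x)\,dh.
\end{align*}
\begin{proposition}\label{proposition:open orbit}
The integral $\cP(\theta_f)$ converges absolutely. The integral $J(f,z)$ converges absolutely for $\Real(z)>1$ and admits meromorphic continuation, and $\cP(\theta_f)=\Res_{z=1/n}J(f,z)$.
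\end{proposition}
\begin{proof}
There are constants $C_v$, equal to $1$ outside $S$, such that $|\Delta(x)|_v\leq C_v\prod_{w|v}\|x\|_w$ on $E_v^2$. Take $T>\prod_vC_v$, and let $\gamma\in G(E)$ have bottom row $x$. If $\Delta(x)\ne0$, then $|\Delta(xh)|=|\Delta(x)|=1$ for all $h\in H(\A)$, so that $\hgt(\gamma h)<T$. If $\Delta(x)=0$, then $x$ is proportional to a vector of $F^2$, so that $\gamma\in B(E)H(F)$.

For $\sigma>1$, the sum of $\hgt(\gamma g)^{1+\sigma}$ over the $\gamma\in B(E)\bs G(E)$ with $\hgt(\gamma g)\leq T$ is bounded in $g$. This is (E3) for the spherical Eisenstein series on the linear group. The absolute convergence of $J(f,z)$ follows.

On $H(\A)$ the truncation involves only the cosets in $B(F)\bs H(F)$. Hence
\begin{align}\label{eq:majorant}
|\theta_f(h)-\Lambda^T\theta_f(h)|\ll\sum_{\gamma\in B(F)\bs H(F),\ \hgt(\gamma h)>T}\hgt(\gamma h)^{1-1/n}.
\end{align}
For $a\in\A^*$ we have $\hgt(\diag(a,a^{-1}))=|a|^2$. By the Iwasawa decomposition, an integral over $B(F)\bs H(\A)$ is therefore an integral over a compact set followed by an integral over $r=\hgt(h)$, with the measure $r^{-2}dr$. In particular the integral of \eqref{eq:majorant} over $[H]$ is $O(T^{-1/n})$, and $\cP(\theta_f)$ converges absolutely.

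For $\Real(z)>1$, the function $\Lambda^T\cE(h;f,z)$ is the sum of the integrand of $J(f,z)$ and
\begin{align*}
\sum_{\gamma\in B(F)\bs H(F)}\Big(f^B(\gamma h)\mathbf 1_{\hgt(\gamma h)\leq T}-M(z)f^B(\gamma h)\mathbf 1_{\hgt(\gamma h)>T}\Big).
\end{align*}
The functions $f^B$ and $M(z)f^B$ are homogeneous in $r$, of degrees $1+z$ and $1-z$. Thus
\begin{align*}
\int\limits_{[H]}\Lambda^T\cE(h;f,z)\,dh=J(f,z)+c_1\frac{T^z}{z}-c_2(z)\frac{T^{-z}}{z},
\end{align*}
where $c_1$ is a constant, $c_2(z)$ is meromorphic with at most a simple pole at $1/n$, and neither depends on $T$. By (E1) and (E3) the left hand side is meromorphic, and its residue at $1/n$ is the integral of $\Lambda^T\theta_f$. Take residues and let $T\to\infty$.
\end{proof}

\subsection{The Euler product}
Let $\cK_S$ be the finite group of $k\in F^*/F^{*n}$ such that $n|\val_v(k)$ for all $v\notin S$. For $c\in E_S^*$ and $m\in F_S^*$, define
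\begin{align}\label{eq:Omega}
\Omega(c,m)=\frac{r_E}{n^{|S_E|}\,\zeta_E^S(2)}\sum_{k\in\cK_S}\big(c,k\bar c^{\,(n-1)/2}\big)_S\prod_{v\in S}A_v\Big(\frac{mk}{c\bar c}\Big).
\end{align}
This depends only on the classes of $c$ and $m$ modulo $n$-th powers.
\begin{theorem}\label{theorem:period}
If $f_w=f_w^0$ for all $w\notin S_E$, then
\begin{align}\label{eq:period}
\cP(\theta_f)=\sum_{c\in E_S^*/E_S^{*n}}\ \int\limits_{F_S}\widehat f_S(c,m)\,\Omega(c,m)\,|m|^{-1/n}\,dm.
\end{align}
\end{theorem}
We first replace the sections by compactly supported functions. At each $w$ choose a continuous compactly supported function $\rho_w\geq0$ on $|E_w^*|_w$, such that $\int_{E_w^*}\rho_w(|u|_w^nr)\,d^*u=1$ for all $r$. For $w\notin S_E$, take the characteristic function of $\{1,q_w^{-1},\ldots,q_w^{1-n}\}$. Put $\varphi_w(x)=f_w(x)\rho_w(\|x\|_w)$. Then
\begin{align}\label{eq:f from phi}
f_w(x)=\int\limits_{E_w^*}\varphi_w(u^nx)|u|_w^{n(1+z)}\,d^*u.
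\end{align}
Let $\varphi_v=\otimes_{w|v}\varphi_w$, and consider the orbital integral
\begin{align*}
\cI_v(y)=\int\limits_{X_y}\varphi_v^\flat(x)\,d_yx,\qquad y\in F_v^*.
\end{align*}
It is holomorphic in $z$ and vanishes for large $|y|$. It is bounded in $y$, because the local densities of the quaternary form $\Delta$ are bounded. The next proposition is proved in \S~\ref{orbital}.
\begin{proposition}\label{proposition:unramified}
Let $v\notin S$, $q=q_v$, and let $\varpi$ be a uniformizer of $F_v$. Then $\cI_v(y)=0$ unless $\val_v(y)=nj$ with $j\geq0$. It equals $1-q^{-2}$ if $j=0$, and $(1-q^{-2})(1-\eta(\varpi)q^{-1})$ if $j>0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theorem:period}]
Let $\Real(z)>1$. The manipulations below are justified by the absolute convergence in Proposition~\ref{proposition:open orbit}.

If $x\in E^2$ and $\Delta(x)\ne0$, then $\prod_v\nu_v(x)=1$ by the product formula, whence $(h\cdot f)(x)=f^\flat(xh)$. We have $\nu_v(u^nx)=\nu_v(x)$, and the $n$-th power map of $E^*$ has a kernel of order $n$. Therefore \eqref{eq:f from phi} implies
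\begin{align*}
J(f,z)=n\int\limits_{E^*\bs\A_E^*}\int\limits_{[H]}\ \sum_{x\in E^2,\ \Delta(x)\ne0}\varphi^\flat(u^nxh)\,|u|_E^{n(1+z)}\,dh\,d^*u.
\end{align*}
For each $k\in F^*$, the rational vectors with $\Delta(x)=k$ form one free orbit of $H(F)$. Unfolding and using \eqref{eq:scaling}, we obtain with $\cI=\prod_v\cI_v$,
\begin{align*}
J(f,z)=n\int\limits_{E^*\bs\A_E^*}\sum_{k\in F^*}\cI\big(k(u\bar u)^n\big)\,|u|_E^{nz}\,d^*u.
\end{align*}
The norm map on idele classes preserves absolute values, has a compact kernel, and its image is the kernel of $\eta$. Hence it takes $d^*u$ to $(r_E/r_F)(1+\eta(a))\,d^*a$. The $n$-th power map of $F^*$ is injective, so
\begin{align}\label{eq:Euler}
J(f,z)=\frac{nr_E}{r_F}\sum_{\chi\in\{1,\eta\}}\ \sum_{k\in F^*/F^{*n}}\ \prod_v\int\limits_{F_v^*}\cI_v(ka^n)\chi(a)|a|^{nz}\,d^*a.
\end{align}

By Proposition~\ref{proposition:unramified} only the classes $k\in\cK_S$ contribute, and if $v\notin S$ and $\val_v(k)=nj$, the factor at $v$ is
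\begin{align*}
|k|_v^{-z}\chi(\varpi)^{j}(1-q^{-2})\frac{1-\eta\chi(\varpi)q^{-1-nz}}{1-\chi(\varpi)q^{-nz}}.
\end{align*}
The factors at $S$ are holomorphic for $\Real(z)>0$. For $\chi=\eta$ the product outside $S$ is
$\pm|k|_S^zL^S(nz,\eta)/(\zeta_F^S(2)\zeta_F^S(nz+1))$, which is holomorphic at $z=1/n$. For $\chi=1$ it is
$|k|_S^z\zeta_F^S(nz)/(\zeta_F^S(2)L^S(nz+1,\eta))$. Thus by Proposition~\ref{proposition:open orbit},
\begin{align}\label{eq:period 1}
\cP(\theta_f)=\frac{r_E}{\zeta_E^S(2)}\sum_{k\in\cK_S}J_k,\qquad J_k=|k|_S^{1/n}\int\limits_{F_S}\cI_S(ka^n)\,da,
\end{align}
where now $z=1/n$.

It remains to express $J_k$ in terms of $\widehat f_S$. By \eqref{eq:push},
\begin{align*}
J_k=\int\limits_{E_S^2}\varphi_S(x)\nu_S(x)\,\delta_S(\Delta(x)/k)\,|\Delta(x)|^{1/n-1}\,dx.
\end{align*}
Write the variable of integration as $(c,cx)$, with $c\in E_S^*$ and $x\in E_S$. The measure becomes $|c|_E^2\,d^*c\,dx$ and $\Delta$ becomes $c\bar c\,\ell(x)$. On the support of $\delta_S$ we have $\nu_S=(c,k\bar c^{\,(n-1)/2})_S$. Since $\prod_{w\in S_E}|n|_w=1$, for an integrable $\phi$ we have
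\begin{align*}
\int\limits_{E_S^*}\phi(c)\,d^*c=n^{-|S_E|}\sum_{c\in E_S^*/E_S^{*n}}\ \int\limits_{E_S^*}\phi(u^nc)\,d^*u.
\end{align*}
Replacing $c$ by $u^nc$ multiplies $|c|_E^2|\Delta|^{1/n-1}$ by $|u|_E^{n+1}$, so the integral over $u$ is \eqref{eq:f from phi}. This gives
\begin{align*}
J_k=n^{-|S_E|}\sum_{c\in E_S^*/E_S^{*n}}\big(c,k\bar c^{\,(n-1)/2}\big)_S\int\limits_{F_S}\phi_c(y)\,\delta_S(c\bar cy/k)\,|y|^{1/n-1}\,dy,
\end{align*}
where
\begin{align*}
\phi_c(y)=|c|_E^{1+1/n}\int\limits_{F_S}f_S\big(c,c(a+\iota y/2)\big)\,da.
\end{align*}
For $m\in F_S$ we have $\psi_E(m(a+\iota y/2))=\psi(my)$, and therefore $\widehat\phi_c(m)=\widehat f_S(c,m)$. The bound $f_w(c,cx)\ll_c(1+|x|_w)^{-1-1/n}$ shows that $\phi_c$ is bounded and integrable. Since $f_S$ is smooth, $\widehat\phi_c$ is compactly supported at the finite places and rapidly decreasing at the archimedean ones. We can apply \eqref{eq:Tate} at each place of $S$, and the integral over $y$ becomes
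\begin{align*}
\int\limits_{F_S}\widehat f_S(c,m)\prod_{v\in S}A_v\Big(\frac{mk}{c\bar c}\Big)|m|^{-1/n}\,dm.
\end{align*}
Substituting this into \eqref{eq:period 1} proves \eqref{eq:period}.
\end{proof}

\subsection{Integrals over horocycles}
For $t>0$, let $a_t\in H(\A)$ be equal to $\diag(t,t^{-1})$ at every archimedean place and to the identity elsewhere.
\begin{theorem}\label{theorem:horocycle}
For every $f$,
\begin{align}\label{eq:horocycle}
\cP(\theta_f)=\lim_{t\to0}\sum_{m\in F^*}W_m(a_t,\theta_f).
\end{align}
\end{theorem}
\begin{proof}
For a function $\varphi$ on $[H]$, put $\lambda_t(\varphi)=\int_{F\bs\A}\varphi(\bu(x)a_t)\,dx$. The character $x\mapsto\psi_E(mx)=\psi(\ell(m)x)$ of $\A$ is trivial exactly when $m\in F$. The Fourier expansion of $\theta_f$ therefore gives $\lambda_t(\theta_f)=\sum_{m\in F}W_m(a_t,\theta_f)$. The term $m=0$ is $O(\hgt(a_t)^{1-1/n})$ and tends to $0$. We must show that $\lambda_t(\theta_f)\to\cP(\theta_f)$.

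The restriction of $\theta_f$ to $H(\A)$ is fixed by a compact open subgroup of the finite adelic points. By strong approximation we may regard it as a function on $Y=\Gamma\bs H(F_\infty)$, for a congruence lattice $\Gamma$. Then $\lambda_t$ is the translate by $a_t$ of the invariant probability measure on a compact orbit of $\bu(F_\infty)$, the expanding horospherical subgroup of $a_t$. Since $a_t$ is unbounded in each simple factor of $H(F_\infty)$, its action on $Y$ is mixing, by the Howe--Moore theorem. Consequently $\lambda_t(\varphi)\to\int_Y\varphi$ for every compactly supported continuous $\varphi$ (see \cite[\S~2.2]{KM}).

To pass to $\theta_f$ we bound the mass in the cusps. Fix a compact neighborhood $\mathcal V$ of the identity in $H(F_\infty)$, and for $\varphi\geq0$ put $\varphi^*(y)=\sup_{g\in\mathcal V}\varphi(yg^{-1})$. There is a bounded neighborhood $\mathcal V^-$ of the identity in the lower triangular subgroup such that $a_t^{-1}\mathcal V^-a_t\subset\mathcal V$ for all $t\leq1$. Then $\varphi(\bu(x)a_t)\leq\varphi^*(\bu(x)ba_t)$ for $b\in\mathcal V^-$. The image of $dx\,db$ under $(x,b)\mapsto\bu(x)b$ has a bounded density on $Y$. Averaging over $x$ and $b$, we find
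\begin{align}\label{eq:thickening}
\lambda_t(\varphi)\ll\int_Y\varphi^*,\qquad\text{uniformly for $t\leq1$.}
\end{align}
Translation by $\mathcal V$ changes heights by a bounded factor, so $|\theta_f|^*$ is integrable by \eqref{eq:majorant}. Apply \eqref{eq:thickening} to the restriction of $|\theta_f|$ to the complement of a large compact set. The contribution of this complement to $\lambda_t(\theta_f)$ is then arbitrarily small, uniformly in $t$, and the result follows.
\end{proof}

\section{The computations at unramified places}\label{unramified}
\subsection{The orbital integrals}\label{orbital}
\begin{proof}[Proof of Proposition~\ref{proposition:unramified}]
Let $\cO_{E_v}=\prod_{w|v}\cO_w$, and let $L\subset\cO_{E_v}^2$ be the set of vectors which are primitive at every $w|v$. Then $\varphi_v$ is the restriction of $\otimes_{w|v}f_w^0$ to $L$, and $\varphi_v^\flat$ is right invariant under $H(\cO_v)$.

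Every orbit of $H(\cO_v)$ in $L$ contains a vector $x=(c,d)$ with $c\in\cO_{E_v}^*$. Indeed, each $w|v$ excludes at most one point of $\mathbb P^1(\cO_v/\varpi)$ as a choice for the first column of $h$, and there are at least three points. For such a vector,
\begin{align*}
\varphi_v^\flat(x)=\nu_v(x)=(c,\Delta(x))_v.
\end{align*}

Assume $n\nmid\val_v(y)$. Choose $u\in\cO_{E_v}^*$ with $(u,y)_v\ne1$ and put $t=u/\bar u$. Then $(t,y)_v=(u,y)_v^2\ne1$ by \eqref{eq:symbols}. Multiplication by $t$ preserves $X_y\cap L$ and its measure, and multiplies $\varphi_v^\flat$ by $(t,y)_v$. Hence $\cI_v(y)=0$.

If $n|\val_v(y)$, then $\varphi_v^\flat=1$ on $X_y\cap L$, and $\cI_v(y)$ is the volume of this set. For any $y$ of valuation $j\geq0$, denote this volume by $p_j$. The integral matrices of determinant $y$ form $1+q+\ldots+q^j$ orbits of $H(\cO_v)$, each of volume $q^{-j}(1-q^{-2})$. Every $x\in\cO_{E_v}^2$ with $\Delta(x)\ne0$ belongs to $tL$ for some $t\in\cO_{E_v}\cap E_v^*$, which is unique up to units. By \eqref{eq:scaling} we obtain the identity of power series
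\begin{align*}
\frac{1-q^{-2}}{(1-Z)(1-q^{-1}Z)}=\frac{\sum_{j\geq0}p_jZ^j}{(1-q^{-1}Z)(1-\eta(\varpi)q^{-1}Z)}.
\end{align*}
Thus $p_0=1-q^{-2}$ and $p_j=(1-q^{-2})(1-\eta(\varpi)q^{-1})$ for $j>0$.
\end{proof}

\subsection{The Hecke relations}\label{Hecke}
From now on $n=3$. For $w\notin S_E$ and $m\in E_w^*$ with $j=\val_w(m)$, put
\begin{align*}
\tau_w(m)=\begin{cases}1&j\geq0,\ j\equiv0\,(3),\\ q_w^{1/3}/g_w(m)&j\geq0,\ j\equiv1\,(3),\\0&\text{otherwise.}\end{cases}
\end{align*}
For $m\in E^*$ let $\tau(m)=\prod_{w\notin S_E}\tau_w(m)$. If $\Sigma$ is any finite set of places of $E$ and $\Phi$ is a function on $E_\Sigma^*/E_\Sigma^{*3}$, put $\Phi^m(c)=(c,m)_\Sigma\,\Phi(c/m)$.
\begin{proposition}\label{proposition:Hecke}
For all $m\in E^*$ and all $\Phi$, $R^S(m,\Phi)=\tau(m)R^S(1,\Phi^m)$.
\end{proposition}
\begin{proof}
Let $\Sigma\supset S_E$ be finite. First assume that $m$ is a unit outside $\Sigma$. If $w\notin\Sigma$ and $\val_w(c)\equiv1\,(3)$, then $g_w(c/m)=(c,m)_w\,g_w(c)$. Since $(c,m)_w^3=1$, \eqref{eq:f0 special} shows that $(c,m)_w\widehat f_w^0(c/m,m)=\widehat f_w^0(c,1)$ for all $c$. Replacing $c$ by $c/m$ in the series and using the product formula, we get
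\begin{align}\label{eq:units}
R^\Sigma(m,\Phi)=R^\Sigma(1,\Phi^m).
\end{align}

Now let $m\in E^*$ be arbitrary, fix $w\notin\Sigma$ and put $q=q_w$. Let $f'$ and $f''$ be the restrictions of $f_w^0$ to $\{|c|_w\geq|d|_w\}$ and $\{|c|_w<|d|_w\}$. Both are fixed by the Iwahori subgroup $I$ of matrices in $G(\cO_w)$ which are upper triangular over the residue field. Put $f_w=f'-qf''$. We claim that at $z=1/3$,
\begin{align}\label{eq:kernel}
\widehat{g\cdot f_w}(c,0)=0,\qquad\text{for all $g$ and $c$.}
\end{align}
Multiplying $g$ on the left by an element of the Borel subgroup only changes $c$ and introduces a scalar. Since $G(E_w)=B(E_w)I\cup B(E_w)w_0I$ with $w_0=\left(\begin{smallmatrix}&-1\\1\end{smallmatrix}\right)$, it is enough to consider $g=1$ and $g=w_0$. By \eqref{eq:f0 special}, $\widehat f_w^0(\cdot,0)=(1+q^{-1})e_0$. The function $f'$ picks out $x\in\cO_w$ in \eqref{eq:f hat} and contributes $e_0$, so $f''$ contributes $q^{-1}e_0$. The function $w_0\cdot f''$ is the restriction of $f_w^0$ to $\{|d|_w<|c|_w\}$. It picks out $|x|_w<1$ and contributes $q^{-1}e_0$, so $w_0\cdot f'$ contributes $e_0$. This proves \eqref{eq:kernel}.

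By \eqref{eq:kernel}, if $f$ has the component $f_w$ at $w$, then $M(z)f^B$ is holomorphic at $z=1/3$, and $\theta_f=0$ by (E2). Put $\Sigma'=\Sigma\cup\{w\}$. By \eqref{eq:W and R} and \eqref{eq:test}, for every $\Phi$ on $E_\Sigma^*/E_\Sigma^{*3}$,
\begin{align}\label{eq:relation}
R^{\Sigma'}\big(m,\Phi\otimes\widehat{f'}(\cdot,m)\big)=q\,R^{\Sigma'}\big(m,\Phi\otimes\widehat{f''}(\cdot,m)\big).
\end{align}
By definition $R^\Sigma(m,\Phi)=R^{\Sigma'}(m,\Phi\otimes\widehat f_w^0(\cdot,m))$, and this vanishes if $m\notin\cO_w$. Let $m\in\cO_w$. Then $\widehat{f'}(\cdot,m)=e_0$, and $\widehat{f''}(\cdot,m)$ is the sum over $l$ in \eqref{eq:f0 hat}. Since $f_w^0=f'+f''$, \eqref{eq:relation} implies
\begin{align}\label{eq:relation 1}
R^\Sigma(m,\Phi)=(1+q^{-1})R^{\Sigma'}(m,\Phi\otimes e_0).
\end{align}
If $\val_w(m)=3i+2$, then $\widehat{f''}(\cdot,m)=(q^{-1}-q^{-i-1}-q^{-i-2})e_0$, and \eqref{eq:relation} forces \eqref{eq:relation 1} to vanish. This proves the proposition when $\tau(m)=0$. If $m=1$, then $\widehat{f''}(\cdot,1)=q^{-4/3}e_1$, and \eqref{eq:relation} reads
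\begin{align}\label{eq:relation 2}
R^{\Sigma'}(1,\Phi\otimes e_1)=q^{1/3}R^{\Sigma'}(1,\Phi\otimes e_0).
\end{align}

Finally assume $\tau(m)\ne0$. Let $\Pi$ be the set of $w\notin S_E$ dividing $m$, and put $\Sigma=S_E\cup\Pi$. By \eqref{eq:relation 1} and \eqref{eq:units},
\begin{align*}
R^S(m,\Phi)=\prod_{w\in\Pi}(1+q_w^{-1})\cdot R^\Sigma\Big(1,\Phi^m\otimes\bigotimes_{w\in\Pi}e_0^m\Big).
\end{align*}
If $\val_w(m)\equiv0\,(3)$, then $e_0^m=e_0$. If $\val_w(m)\equiv1\,(3)$, then $g_w(c)=(c,m)_w\,g_w(m)$ for $\val_w(c)\equiv1\,(3)$, so that $e_0^m=e_1/g_w(m)$. By \eqref{eq:relation 2}, in both cases we may replace $e_0^m$ with $\tau_w(m)e_0$. Now \eqref{eq:relation 1} with $m=1$ completes the proof.
\end{proof}

\subsection{Coefficients with index in $F$}
For $m\in F^*$, put $b(m)=\tau(m)|m|_S^{1/3}$, where $|m|_S=\prod_{v\in S}|m|_v$. Let $\cO_S$ be the ring of $S$-integers of $F$.
\begin{lemma}\label{lemma:b}
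If $m\cO_S=\mathfrak a\mathfrak b^3$ with integral ideals $\mathfrak a,\mathfrak b$ and $\mathfrak a$ squarefree, then $b(m)=\cN\mathfrak b$. Otherwise $b(m)=0$.
\end{lemma}
\begin{proof}
Let $v\notin S$, $q=q_v$, and assume $\val_v(m)\equiv1\,(3)$. Since $\prod_{w|v}q_w=q^2$, it suffices to show $\prod_{w|v}g_w(m)=q$. By \eqref{eq:symbols},
\begin{align*}
\prod_{w|v}g_w(m)=\sum_{d\in(\cO_{E_v}/\varpi)^*}(d,m)_v\,\psi(\ell(d)/\varpi).
\end{align*}
The character $d\mapsto(d,m)_v$ is nontrivial, but is trivial on $(\cO_v/\varpi)^*$. We average over multiplication of $d$ by this subgroup. The last factor is then replaced with $(q\mathbf 1_{\ell(d)\equiv0}-1)/(q-1)$. Now $\ell(d)\equiv0$ exactly when $d\in(\cO_v/\varpi)^*$, so the sum equals $q$.
\end{proof}

In the next lemma, a real number $y>0$ acts on $F_S$ by scaling the archimedean coordinates. Put $e=[F:\Q]$.
\begin{lemma}\label{lemma:mean}
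Let $\phi$ be a function on $F_S$ which is the product of a Schwartz--Bruhat function at the finite places and a continuous rapidly decreasing function on $F_\infty$. Then
\begin{align*}
\lim_{y\to0}y^{e}\sum_{m\in F^*}b(m)\phi(ym)=\int\limits_{F_S}\phi(m)\,dm.
\end{align*}
\end{lemma}
\begin{proof}
A nonzero ideal $\mathfrak n$ of $\cO_S$ is a lattice of covolume $\cN\mathfrak n$ in $F_S$. Hence
\begin{align}\label{eq:Riemann}
y^e\sum_{0\ne m\in\mathfrak n}\phi(ym)\longrightarrow\frac1{\cN\mathfrak n}\int\limits_{F_S}\phi(m)\,dm.
\end{align}
The left hand side is $O(1/\cN\mathfrak n)$, uniformly in $y$ and $\mathfrak n$. Indeed, the elements which contribute lie in a fractional ideal of $F$ of norm $\asymp\cN\mathfrak n$. The nonzero elements of this ideal have length $\gg\cN\mathfrak n^{1/e}$ in $F_\infty$, so the number of those of length at most $r$ is $O(r^e/\cN\mathfrak n)$ for all $r>0$.

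By Lemma~\ref{lemma:b}, $b(m)$ is the sum of $\mu(\mathfrak d)\cN\mathfrak b$ over the pairs of ideals with $m\in\mathfrak b^3\mathfrak d^2$, where $\mu$ is the M\"obius function. By \eqref{eq:Riemann} and dominated convergence, the limit is $\int\phi$ multiplied by
$\sum_{\mathfrak b,\mathfrak d}\mu(\mathfrak d)\,\cN\mathfrak b^{-2}\,\cN\mathfrak d^{-2}=1$.
\end{proof}

\section{The value of the constant}\label{conclusion}
\subsection{The main theorem}
Let $F$ be any number field with $\omega\notin F$, let $E=F(\omega)$ and $n=3$. Recall the function $\Omega$ of \eqref{eq:Omega}.
\begin{theorem}\label{theorem:main}
For every function $\Phi$ on $E_S^*/E_S^{*3}$,
\begin{align}\label{eq:main}
\Res_{s=5/6}D(s,\Phi)=\sum_{c\in E_S^*/E_S^{*3}}\Phi(c)\,\Omega(c,1).
\end{align}
If $f_w=f_w^0$ for all $w\notin S_E$, then for all $m\in E^*$ and $g\in\widetilde G(E_S)$,
\begin{align}\label{eq:main coefficients}
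W_m(g,\theta_f)=\tau(m)\sum_{c\in E_S^*/E_S^{*3}}(c,m)_S\,\widehat{g\cdot f_S}(c/m,m)\,\Omega(c,1).
\end{align}
\end{theorem}
Any $f$ satisfies the assumption when $S$ is large enough.
\begin{proof}
We use the test vector of \eqref{eq:test}, with $\Sigma=S_E$ and $z=1/3$. Choose $\phi_0$ such that $\widehat\phi_0$ is the characteristic function of a compact open subgroup of $E_{\Sigma_0}^{*3}$. At each archimedean place $w$, apply the Laplacian of $\bu(E_w)$ to the vector. Up to a nonzero constant, which we discard, this multiplies $\phi_\infty(m)$ by $|m|_w$. Outside $S_E$ take $f_w^0$. For the resulting $f$ and $m\in F_S$,
\begin{align*}
\widehat f_S(c,m)=\Phi(c)\,|m|^{1/3}\phi(m),
\end{align*}
where $\phi$ is nonnegative, not identically zero, and satisfies the assumptions of Lemma~\ref{lemma:mean}. The factors $|m|_w$ make $\phi$ continuous where an archimedean coordinate vanishes.

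If $\phi(m)\ne0$, then $m$ is a cube in $E_S^*$. Its norm $m^2$ is a cube in $F_S^*$, hence so is $m$. For such $m$ we have $\Omega(c,m)=\Omega(c,1)$ and $\Phi^m=\Phi$. On the one hand, Theorem~\ref{theorem:period} now gives
\begin{align}\label{eq:first}
\cP(\theta_f)=\sum_{c\in E_S^*/E_S^{*3}}\Phi(c)\,\Omega(c,1)\cdot\int\limits_{F_S}\phi(m)\,dm.
\end{align}

On the other hand, a change of variables in \eqref{eq:f hat} shows that
\begin{align*}
\widehat{a_t\cdot f_S}(c,m)=t^{4e/3}\widehat f_S(c,t^2m)=t^{2e}|m|_S^{1/3}\phi(t^2m)\Phi(c).
\end{align*}
By \eqref{eq:W and R} and Proposition~\ref{proposition:Hecke}, for $m\in F^*$,
\begin{align*}
W_m(a_t,\theta_f)=t^{2e}\,b(m)\phi(t^2m)\,R^S(1,\Phi).
\end{align*}
Theorem~\ref{theorem:horocycle} and Lemma~\ref{lemma:mean} imply
\begin{align}\label{eq:second}
\cP(\theta_f)=R^S(1,\Phi)\cdot\int\limits_{F_S}\phi(m)\,dm.
\end{align}
The integral of $\phi$ is positive, so \eqref{eq:main} follows by comparing \eqref{eq:first} and \eqref{eq:second}. Then \eqref{eq:main coefficients} follows from \eqref{eq:W and R} and Proposition~\ref{proposition:Hecke}.
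\end{proof}

\subsection{Two special cases}
Let $h_S\geq1$ be the number of elements of $\cK_S$ which are cubes in $F_S^*$.
\begin{corollary}\label{corollary:positive}
We have
\begin{align*}
\Res_{s=5/6}\sum_{c\in C_S}\frac{(\bar c,c)_S\,g(c)}{\cN\mathfrak c^{s}}=3^{|S_E|-|S|}\,h_S\,\frac{r_E}{\zeta_E^S(2)}\prod_{v\in S}\Gamma_v(1)>0.
\end{align*}
\end{corollary}
\begin{proof}
The group $E_S^*/E_S^{*3}$ has order $9^{|S_E|}$. It is the product of the subgroup $F_S^*/F_S^{*3}$, on which the involution is trivial, and the subgroup on which the involution is inversion. Both are isotropic for the perfect pairing $(\cdot,\cdot)_S$, so they are dual to each other and have order $3^{|S_E|}$. Write $c=c^+c^-$ accordingly; then $c\bar c=(c^+)^2$ modulo cubes.

With $\Phi(c)=(\bar c,c)_S$, the double sum in \eqref{eq:main} and \eqref{eq:Omega} is $\sum_{k}\sum_c(c^-,k)_S\prod_{v}A_v(k/(c^+)^2)$. The sum over $c^-$ equals $3^{|S_E|}$ if $k\in F_S^{*3}$, and vanishes otherwise. By \eqref{eq:Airy}, the sum over $c^+$ equals $3^{|S_E|-|S|}\prod_{v}\Gamma_v(1)$.
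\end{proof}

\begin{example}
Let $F=\Q$, $S=\{3,\infty\}$, and let $\psi$ be the standard character. Then $|S_E|=2$, $\cK_S=\{1,3,9\}$, and
\begin{align*}
\frac{r_E}{\zeta_E^S(2)}=\frac{\pi}{4\sqrt3\,\zeta_E(2)},\qquad
A_\infty=\frac{2\Gamma(1/3)\cos(\pi/6)}{3(2\pi)^{1/3}}=\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.
\end{align*}
If $y\in\Z_3^*$, then $A_3(y)=1$. Indeed, $\Gamma_3(\chi)=1+\chi(3)3^{-1/3}$ for the three unramified characters $\chi$, and the terms of a ramified character and its unramified twists cancel.

Let $\Phi$ be the characteristic function of the image of $1+3\Z_3[\omega]$ in $E_S^*/E_S^{*3}$. This subgroup has order $9$, and $D(s,\Phi)$ is the series in \eqref{eq:Patterson}. On this subgroup $(c,\bar c)_S=1$ by cubic reciprocity, while $c\mapsto(c,3)_S$ is nontrivial on the classes of norm $1$. Hence the terms $k=3$ and $k=9$ cancel, and the term $k=1$ gives $9A_\infty$. Thus \eqref{eq:main} reduces to Patterson's formula \eqref{eq:Patterson}.
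\end{example}

\end{document}
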